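\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry,hyperref}
\setlist[enumerate]{label={\normalfont(\roman*)}}
\newcommand{\se}{\subseteq}
\newcommand{\sm}{\smallsetminus}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cZ}{\mathcal Z}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{keylemma}[theorem]{Key Lemma}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{mainresult}{Theorem}
\newtheorem{maincorollary}[mainresult]{Corollary}
\theoremstyle{definition}
\newtheorem{challenge}{Challenge}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[A canonical decomposition of all finite graphs]{A canonical decomposition of all finite graphs\\ into unbreakable parts and wheels}
\author{Claude}
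\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $k$, we show that every finite graph has a canonical tree-decomposition of bounded adhesion in which each part is either unbreakable by separations of order at most $k$, or a wheel. No connectivity is assumed. The decomposition has logarithmic depth and can be computed deterministically in time $f(k)\,(n+m)\log^2 n$.

As a corollary, we characterise the graph classes that have canonical tree-decompositions into unbreakable parts alone: the only obstructions are wheels with many rotations.
\end{abstract}

\maketitle

\section{Introduction}

\begin{problem}\label{prob}
Given $k$, can every graph be cut canonically, along separators of bounded size, into parts that are highly cohesive at order $k$ or `basic'?
\end{problem}

A construction is \emph{canonical} if it commutes with isomorphisms. For $k\le 2$, Problem~\ref{prob} is solved by splitting a graph into blocks and applying Tutte's theorem~\cite{Tutte} to each block. Carmesin and Kurkofka~\cite{CK} extended Tutte's theorem to 3-connected graphs. Kurkofka and Planken~\cite{KP} extended it to 4-connected graphs, and asked for such a theorem for every~$k$. The problem also arises in isomorphism testing, where Lokshtanov, Pilipczuk, Pilipczuk and Saurabh~\cite{LPPS22} had to work around the lack of a canonical decomposition into highly cohesive bags.

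We solve Problem~\ref{prob} for all $k$ and all finite graphs.\medskip

\noindent\textbf{Background.}
We use a standard notion of cohesion. A vertex set $X$ is \emph{$(q,k)$-unbreakable} in a graph $G$ if every separation $(A,B)$ of $G$ of order at most $k$ satisfies $|A\cap X|\le q$ or $|B\cap X|\le q$. This is a coarse form of quasi-$(k+1)$-connectivity. Every graph has a tree-decomposition of bounded adhesion into unbreakable bags~\cite{CLPPS,Kor}. Asking for a canonical one raises two difficulties.

\begin{challenge}\label{ch1}
Every canonical tree-decomposition of a cycle has a bag containing all vertices. For a long cycle, this bag is not $(q,2)$-unbreakable. The same happens for circular ladders, for long thin tori, and for all of these with hubs added.
\end{challenge}

\begin{challenge}\label{ch2}
Tutte-type theorems describe the separations of minimum order, whose crossings are controlled by submodularity. They are hard to iterate, because the parts produced at order $k$ are only approximately $(k+1)$-connected. Already the step from $3$ to $4$ in~\cite{KP} modifies the graph.
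\end{challenge}

\noindent\textbf{Decomposing all graphs.}
We address these as follows.\smallskip

\textbf{Ad Challenge~\ref{ch1}.}
We allow one type of basic part. A \emph{$k$-wheel} with \emph{centre} $Z$ is a graph $\tau$ with a set $Z\se V(\tau)$ and a cycle-decomposition of $\tau-Z$ such that, for some $w$ with $1\le w\le k/2$,
\begin{itemize}
\item the adhesion-sets are distinct and have size $w$, and
\item every bag is the union of its two adhesion-sets and contains $w$ disjoint paths between them.
\end{itemize}
For $w=1$, this says that $\tau-Z$ is a cycle.\smallskip

\textbf{Ad Challenge~\ref{ch2}.}
We do not proceed order by order. We consider the least order $j$ of a separation that has a constant fraction of the vertices on either side. Between sets of linear size, the graph then behaves as if it were $j$-connected. This suffices to find one canonical bag, and the other bags are found recursively.

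\begin{mainresult}\label{main}
For every $k\ge1$ there is $q=q(k)$ such that every finite graph $G$ has a canonical tree-decomposition $\cT_k(G)$ of adhesion at most $q$ in which every bag satisfies one of the following:
\begin{enumerate}
\item it is $(q,k)$-unbreakable in $G$;
\item its torso is a $k$-wheel whose centre has at most $q$ vertices.
\end{enumerate}
The centres and cycle-decompositions of the wheels are canonical too. Moreover, there is a computable function $f$ such that, if $G$ has $n\ge 2$ vertices and $m$ edges, then $\cT_k(G)$ has depth at most $f(k)\log n$ and can be computed deterministically, with its wheels, in time $f(k)\,(n+m)\log^2n$.
\end{mainresult}

\begin{remark}
In (i) the bag is unbreakable in $G$ itself. This is stronger than being unbreakable in its torso, since the adhesion-sets may have more than $k$ vertices.
\end{remark}

The \emph{spin} of a wheel of $\cT_k(G)$ is the number of rotations of its cycle that are induced by automorphisms of $G$ fixing its node. The next result shows that Challenge~\ref{ch1} describes the only obstruction to canonicity.

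\begin{maincorollary}\label{cor}
For every class $\mathcal G$ of finite graphs, the following are equivalent:
\begin{enumerate}
\item for every $k$ there is $q'$ such that the graphs in $\mathcal G$ have canonical tree-decompositions of adhesion at most $q'$ into $(q',k)$-unbreakable bags;
\item for every $k$, the wheels of the decompositions $\cT_k(G)$ with $G\in\mathcal G$ have bounded spin.
\end{enumerate}
\end{maincorollary}

\noindent\textbf{Comparison to earlier decompositions.}
The closest result is due to Bourneuf, Carmesin, Kurkofka and Planken~\cite{BCKP}. They show that every $(q,k-1)$-unbreakable graph has a cactus-decomposition which displays all separations of order at most $k$ up to bounded edit-distance. Their construction starts from a choice of a maximal nested set, and it is iterated by passing to minors. Theorem~\ref{main} needs no hypothesis on $G$, gives a single decomposition of $G$ itself, and is canonical. On the other hand, it does not claim to display all small separations.

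The canonical tree-decompositions of~\cite{CDHH} distinguish tangles, but their parts need be neither unbreakable nor basic. The decompositions used for isomorphism testing in~\cite{LPPS17,LPPS22} are canonical only once some initial choices have been fixed.

For $k\le4$, the exact theorems of~\cite{Tutte,CK,KP} remain sharper on the graphs to which they apply. Our $q(k)$ is doubly exponential, and our separations are not characterised by total-nestedness.\medskip

\noindent\textbf{Algorithmic aspects.}
Without canonicity, unbreakable decompositions can be found in linear time~\cite{Kor}; see also~\cite{ALLLS}. Thus, for fixed $k$, canonicity costs only a factor of $O(\log^2 n)$. We do not settle the conjecture from~\cite{KP} that the tetra-separation decomposition can be computed in linear time.

\subsection{Overview of the proof}
The main step is the Centre Lemma (\ref{centre}):
\[
\textit{Every connected graph has a canonical balanced bag that is unbreakable or a wheel.}
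\]
Here `balanced' means that every component left by the bag misses a constant fraction of the vertices and has a bounded neighbourhood.

If no separation of order at most $k$ has two large sides, we obtain the bag by trimming off the small sides. Otherwise we consider the least order $j$ of such a separation. A \emph{cross} is a pair of separations of order $j$ with four large corners. If its links are nonempty, it lets us unroll the graph, minus a few hubs, into an infinite strip. We arrange minimum cuts of this strip in a canonical chain, which projects to a wheel. Either this wheel has a heavy bag, which gives a canonical balanced separator, or it is the only such wheel. If there is no cross, then we find a canonical separator either where the separations of order $j$ stop moving in small steps, or where they pass the middle of the graph.

For the running time, we list the separations of order at most $k$ up to a small error. This list is not canonical. We therefore choose the definitions so that every object they select arises from the list and can be recognised by an exact test.\medskip

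\noindent\textbf{More related work.}
Several ingredients are borrowed. The trimming in Section~\ref{sec:core} uses the \emph{chips} of Cygan et al.~\cite{CLPPS}. Cutting along many extremal separators at once, as in Lemma~\ref{shrink}, is an idea from~\cite{LPPS17}. The use of spanning trees in Section~\ref{sec:list} is in the spirit of Feige and Mahdian~\cite{FM}, and balanced unbreakable sets are used to obtain small depth in~\cite{ALLLS}. Wheels formed by crossing minimum separators appear in~\cite{PY,CK,KP}, and coverings are used to construct flowers in~\cite{BCKP}. Cyclic structure as the alternative to cohesion was found for vertex-transitive graphs by DeVos and Mohar~\cite{DM}.\medskip

\noindent\textbf{Organisation of the paper.}
Section~\ref{sec:term} fixes terminology. Section~\ref{sec:proofs} derives Theorem~\ref{main} and Corollary~\ref{cor} from two key lemmata. The first is proved in Section~\ref{sec:core}. Sections~\ref{sec:list}--\ref{sec:tube} treat the list, crosses, rings and the cross-free case. Section~\ref{sec:centre} combines these to prove the second.

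\section{Essential terminology}\label{sec:term}

We fix $k\ge1$. A quantity is \emph{bounded} if it is at most a computable function of $k$, and the constants in `linear time' and in $O(\cdot)$ are bounded. Graphs are finite, except for the covers in Section~\ref{sec:cross}. We identify components with their vertex sets. For a vertex set $D$, we write $N(D)$ for its set of neighbours outside $D$, and $N[D]:=D\cup N(D)$.

\subsection{Separations}
A \emph{separation} of $H$ is a pair $(A,B)$ with $A\cup B=V(H)$ and no edge between $A^\circ:=A\sm B$ and $B^\circ:=B\sm A$. We allow $A^\circ$ and $B^\circ$ to be empty. Its \emph{sides} are $A$ and $B$, its \emph{separator} is $A\cap B$, and its \emph{order} is $|A\cap B|$. We write $(A,B)\le(A',B')$ if $A\se A'$ and $B\supseteq B'$. The \emph{meet} and \emph{join} of two separations are $(A\cap A',B\cup B')$ and $(A\cup A',B\cap B')$. Their orders have the same sum as those of $(A,B)$ and $(A',B')$.

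A \emph{$P$--$Q$ separation} is one with $P\se A$ and $Q\se B$. Those of minimum order $\lambda$ are closed under meets and joins, so there is a least and a greatest one. We call these the \emph{leftmost} and the \emph{rightmost} $P$--$Q$ separation. By Menger's theorem there are $\lambda$ disjoint $P$--$Q$ paths, and each minimum separator has exactly one vertex on each of them. Using augmenting paths, we can decide in linear time whether $\lambda\le k$, and if so find these paths and both extremal separations.

\subsection{Decompositions}
The \emph{adhesion-sets} of a tree-decomposition are the intersections of adjacent bags, and its \emph{adhesion} is their maximum size. The \emph{torso} of a bag is the graph it induces, with its adhesion-sets completed to cliques. A \emph{cycle-decomposition} is defined in the same way as a tree-decomposition, with a cycle in place of the tree.

For $X\se V(H)$, the \emph{torso of $X$ in $H$} arises from $H[X]$ by completing $N(D)$ to a clique for every component $D$ of $H-X$.

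\section{Proofs of Theorem~\ref{main} and Corollary~\ref{cor}}\label{sec:proofs}

We first state the two key lemmata. Put $\beta(\ell):=\ell+\ell^{\ell+2}$.

\begin{keylemma}[Core Lemma]\label{core}
Let $\ell\in\{k,2k\}$. Let $H$ be connected, and let $W$ be a $(p,\ell)$-unbreakable set in $H$ with $|W|>3p$. There is a nonempty set $X\se V(H)$, the \emph{core}, which is canonical for $(H,W,p,\ell)$ and satisfies:
\begin{enumerate}
\item $|A\cap X|\le\beta(\ell)$ for every separation $(A,B)$ of order at most $\ell$ with $|A\cap W|\le p$;
\item every component $D$ of $H-X$ has $|N(D)|\le\beta(\ell)$ and $|N[D]\cap W|\le p$.
\end{enumerate}
It can be computed in linear time if $W$ is a clique and $p=\ell$, and also if $W=V(H)$ and $\ell\le p<|H|/(\ell+3)$.
\end{keylemma}

\begin{keylemma}[Centre Lemma]\label{centre}
There are computable $c=c(k)\ge k$ and $\gamma=\gamma(k)>0$ such that every connected graph $H$ has a canonical nonempty set $X\se V(H)$ with the following properties.
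\begin{enumerate}
\item Every component of $H-X$ has at most $(1-\gamma)|H|$ vertices and at most $c$ neighbours.
\item Either $X$ is $(c,k)$-unbreakable in $H$, or the torso of $X$ is a $k$-wheel with a canonical centre of size at most $k$ and a canonical cycle-decomposition.
\end{enumerate}
If $H$ has $n\ge2$ vertices and $m$ edges, all this can be computed in time $O(m\log n)$.
\end{keylemma}

The next lemma keeps the adhesion bounded. For a connected set $C\se V(G)$, let $G_C$ be the graph on $N[C]$ formed by the edges with an end in $C$.

\begin{lemma}\label{shrink}
Let $C\se V(G)$ be connected, and assume that $S:=N(C)$ is not $(k,k)$-unbreakable in $G_C$. For all $P,Q\se S$ of size $k+1$, take the leftmost $P$--$Q$ separation of $G_C$ if its order is at most $k$. Let $X$ be the set of vertices of $C$ in their separators. Then every component $C'$ of $G[C]-X$ has $|N(C')|<|S|$. In particular, $X\neq\emptyset$.
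\end{lemma}

\begin{proof}
By assumption there is at least one such separation. Enumerate them as $(A_i,B_i)$, exchanging sides so that $C'\se A_i^\circ$. Each is a minimum $P_i$--$Q_i$ separation for two $(k+1)$-subsets of $S$. Put $Y_i:=C\sm B_i$. Then $N(Y_1)\se (S\sm Q_1)\cup(A_1\cap B_1)$, so $|N(Y_1)|<|S|$.

We claim that $|N(Y\cap Y_i)|\le|N(Y)|$ for every $Y\se C$. A vertex $v\in N(Y\cap Y_i)\sm N(Y)$ lies in $Y\cap A_i\cap B_i$. Fix $|A_i\cap B_i|$ disjoint $P_i$--$Q_i$ paths, and follow the one through $v$ from $v$ to $Q_i$. As $Q_i$ avoids $Y$, it has a first vertex outside $Y$. This vertex lies in $N(Y)\cap B_i^\circ$, and hence not in $N(Y\cap Y_i)$. Distinct $v$ give distinct vertices, which proves the claim.

So $|N(\bigcap_iY_i)|<|S|$. Finally, $C'$ is a component of $G[\bigcap_iY_i]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume that $G$ is connected, as otherwise we join the decompositions of its components to a root with an empty bag. Put $b:=\beta(2k)>6k$ and $a:=b+c$. For every nonempty connected set $C$ with neighbourhood $S$, we define a nonempty set $X(C)\se C$ by one of three rules.
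\begin{enumerate}[label=(R\arabic*)]
\item If $|S|\le b$, we apply the Centre Lemma to $G[C]$.
\item If $|S|>b$ and $S$ is not $(k,k)$-unbreakable in $G_C$, we apply Lemma~\ref{shrink}.
\item Otherwise, we complete $S$ to a clique in $G_C$ and apply the Core Lemma with $W=S$ and $p=\ell=2k$. By its assertion (ii), the core includes $S$ and leaves only components with at most $b<|S|$ neighbours. So the core meets $C$. We let $X(C)$ be its intersection with $C$.
\end{enumerate}
The root of $\cT_k(G)$ is $V(G)$. The children of a node $C$ are the components of $G[C]-X(C)$, and the bag of $C$ is $N(C)\cup X(C)$. This is a tree-decomposition, and $N(C)$ is the adhesion-set between $C$ and its parent. It is canonical because the rules are.

\emph{Adhesion and depth.} Under (R1), every child has at most $a$ neighbours and at most $(1-\gamma)|C|$ vertices. Under (R2) and (R3), every child has fewer neighbours than $C$. So the adhesion is at most $a$, and (R1) is used at one of any $c+1$ consecutive nodes on a path from the root. Hence the depth is $O(\log n)$.

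\emph{Bags.} Let $q:=a+ka^{2k+2}$. Under (R2), the bag has at most $q$ vertices.

Under (R3), a separation of $G$ of order at most $k$ induces a separation $(A,B)$ of $G_C$, and $|A\cap S|\le k$, say. Then $(A,B\cup S)$ has order at most $2k$ and remains a separation when $S$ is completed. So $A$ contains at most $b$ vertices of the bag.

Under (R1), suppose first that $X(C)$ is $(c,k)$-unbreakable in $G[C]$. Then the bag is $(a,k)$-unbreakable in $G$. Otherwise the torso of $X(C)$ in $G[C]$ is a $k$-wheel with some centre $Z$. Then the torso of the bag is a $k$-wheel with centre $Z\cup S$ and the same cycle-decomposition.

\emph{Running time.} Rules (R2) and (R3) take time linear in the size of $G_C$, and (R1) takes an extra factor of $O(\log n)$. The nodes of a given depth are disjoint sets, so their graphs $G_C$ have total size $O(n+m)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
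(ii) $\Rightarrow$ (i). Consider a wheel of $\cT_k(G)$ with node $C$ and spin $s$. Among the edges $e$ of its cycle, mark those for which $(G,C,e)$ has the least isomorphism type, in some fixed ordering of these types. The marked edges form an orbit of the stabiliser of $C$, so there are at most $2s$ of them.

Let $V_d$ be the union of the centre and all bags of the cycle at distance $d$ from the set of ends of marked edges. Then $V_0,V_1,\dots$ is a path-decomposition of the torso, and $|V_d|\le q+4sk$. Replace the node $C$ with this path. Attach its parent to $V_0$, and attach each child to the first $V_d$ that includes its adhesion-set. Doing this for all wheels yields~(i).

(i) $\Rightarrow$ (ii). Consider a wheel of $\cT_k(G)$ with spin $s$, and let $\alpha$ be an automorphism that generates its rotations. The wheel comes from a ring in the sense of Section~\ref{sec:ring}. Its body $H_0$ is connected and $\alpha$-invariant.

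In any canonical tree-decomposition of $G$, the nodes whose bags meet $H_0$ form an $\alpha$-invariant subtree. The bag or adhesion-set at the middle of this subtree is $\alpha$-invariant and meets $H_0$. So some bag includes the $\alpha$-orbit of a vertex of $H_0$. Assign every item of the ring to its first slab, and cut the cycle into two halves. As this assignment commutes with $\alpha$, each half receives at least $\lfloor s/2\rfloor$ vertices of the orbit. The two halves define a separation of $G$ whose separator consists of the centre and two adhesion-sets of the wheel. So its order is at most $q+k$. Now (i), applied with $q+k$ in place of $k$, bounds $s$.
\end{proof}

\section{Cores}\label{sec:core}

In this section we prove the Core Lemma, and we assume its hypotheses. A \emph{pocket} is a nonempty connected set $D$ with $|N(D)|\le\ell$ and $|N[D]\cap W|\le p$. A \emph{chip} is a maximal pocket. The \emph{core} $X$ consists of the vertices that lie in no chip, together with the neighbourhoods of all chips. It is nonempty because $H$ is connected and $V(H)$ is not a pocket.

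\begin{lemma}\label{fewchips}
Every vertex lies in at most $\ell^\ell$ chips.
\end{lemma}

\begin{proof}
Let $Y$ be a nonempty connected subset of a pocket. Let $\lambda(Y)$ be the least value of $|N(D)|$ over the pockets $D\supseteq Y$, and let $D^*$ be maximal among those attaining it. We show by downward induction on $\lambda(Y)$ that at most $\ell^{\ell-\lambda(Y)}$ chips include $Y$.

Let $D\supseteq Y$ be a chip. Considering the component of $H[D\cap D^*]$ that includes $Y$, we see that $|N(D\cap D^*)|\ge\lambda(Y)$. Since $|N(\cdot)|$ is submodular, $|N(D\cup D^*)|\le\ell$. The set $N[D\cup D^*]$ contains at most $2p$ vertices of $W$, so it misses more than $p$ of them. As $W$ is unbreakable, it contains at most $p$. So $D\cup D^*$ is a pocket, and $D^*\se D$.

Thus either $D^*$ is the only chip including $Y$, or every such chip includes $D^*\cup\{u\}$ for one of the at most $\ell$ vertices $u\in N(D^*)$. In the latter case $\lambda(D^*\cup\{u\})>\lambda(Y)$ by the maximality of $D^*$, and induction applies.
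\end{proof}

\begin{proof}[Proof of assertions {\normalfont(i)} and {\normalfont(ii)} of the Core Lemma]
(i). Let $u\in X\cap A^\circ$. The component $D$ of $H[A^\circ]$ containing $u$ is a pocket, so $u$ lies in a chip. Hence $u\in N(D')$ for some chip $D'$. This chip meets $A\cap B$, as otherwise $D'\subsetneq D$. By Lemma~\ref{fewchips}, at most $\ell^{\ell+1}$ chips meet $A\cap B$. So there are at most $\ell^{\ell+2}$ such vertices $u$.

(ii). A component $D$ of $H-X$ meets some chip $D'$ and avoids $N(D')$. So $D\se D'$ and $N(D)\se X\cap N[D']$. Apply (i) to the separation $(N[D'],V(H)\sm D')$.
\end{proof}

The algorithm uses two known results. The first is part of Korhonen's theorem on $(\ell+1)$-lean tree-decompositions.

\begin{theorem}[\cite{Kor}]\label{lean}
For fixed $\ell$, a tree-decomposition of adhesion at most $\ell$ into $(\ell,\ell)$-unbreakable bags can be computed deterministically in linear time.
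\end{theorem}

Let $U,Q$ be disjoint vertex sets. A set $S$ that avoids $U\cup Q$ and separates $U$ from $Q$ is \emph{important} if it is minimal with these properties, and no such set of at most $|S|$ vertices leaves a proper superset of vertices reachable from $U$.

\begin{theorem}[see {\cite[Chapter~8]{book}}]\label{important}
There are at most $4^\ell$ important sets of size at most $\ell$. For fixed $\ell$, they can be listed in linear time.
\end{theorem}

\begin{lemma}\label{bag}
In both algorithmic cases of the Core Lemma, we can find in linear time a set $V_t\se V(H)$ such that every component of $H-V_t$ has at most $\ell$ neighbours, and every separation $(A,B)$ of order at most $\ell$ satisfies
\[ |A\cap W|\le p\iff|A\cap V_t|\le\ell. \]
\end{lemma}

\begin{proof}
We choose a bag $V_t$ of the decomposition from Theorem~\ref{lean}. It suffices to prove `$\Leftarrow$'. Indeed, $|A\cap W|\le p$ implies $|B\cap W|>p$, hence $|B\cap V_t|>\ell$, and hence $|A\cap V_t|\le\ell$.

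If $W$ is a clique, any bag including $W$ will do. If $W=V(H)$, direct every edge of the tree towards its side with more than $p$ vertices, and let $t$ be a sink. Then every component of $H-V_t$ has at most $p$ vertices. Suppose that $Z:=A\cap V_t$ has size at most $\ell$. At most $\ell$ components of $H-V_t$ meet $A\cap B$. The others that meet $A$ are components of $H-Z$. They have at most $p$ vertices in total: otherwise some union of them has size in $(p,2p]$, contradicting that $V(H)$ is unbreakable. So $|A|\le(\ell+2)p$. Hence $|B|>p$, and therefore $|A|\le p$.
\end{proof}

\begin{proof}[Proof of the running time in the Core Lemma]
Let $\tau$ be the torso of the set $V_t$ from Lemma~\ref{bag}. The components of $H-V_t$ are pockets, so every chip avoiding $V_t$ is one of them.

Let $D$ be a chip with $U:=D\cap V_t\ne\emptyset$. Then $U$ is connected in $\tau$ and has at most $\ell$ vertices. At most $\ell$ components of $H-V_t$ meet $N(D)$, and all others adjacent to $U$ lie in $D$. So every vertex of $U$ has degree at most $\ell+\ell^2$ in $\tau$. We enumerate all sets $U$ with these three properties. Each vertex lies in a bounded number of them.

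For each $U$, let $H_U$ consist of $U$, the components of $H-V_t$ adjacent to $U$, and all edges incident with these, including their ends. The graphs $H_U$ have linear total size. For every $Z\se N_\tau(U)$ with $|U|+|Z|\le\ell$, list the important sets of size at most $\ell-|Z|$ between $U$ and $N_\tau(U)\sm Z$ in $H_U-Z$. For each, record the set of vertices that remain reachable from $U$, if it is connected. By Lemma~\ref{bag}, the recorded sets are pockets. The chip $D$ is recorded for $Z=N(D)\cap V_t$, since otherwise it would extend to a larger pocket.

Together with the components of $H-V_t$, we now have a family of pockets that contains all chips and covers each vertex a bounded number of times. Its maximal members, and hence the core, can be found in linear time.
\end{proof}

\section{Patterns: a tool for listing separations}\label{sec:list}

For the rest of the paper, we put
\[
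\delta_i:=\frac{4^{i-k}}{10^4k}\quad(0\le i\le k),\qquad
\eta:=\frac{\delta_0}{2k+2^k(k+3)},\qquad \gamma:=(k+3)\eta,
\]
and $H$ denotes a connected graph with $n\ge1/\eta$ vertices. Note that $\delta_0n\ge2k$.

A component is \emph{small} if it has at most $\eta^2n$ vertices, and \emph{large} otherwise. A set $S$ of at most $k$ vertices \emph{shatters} $H$ if the small components $D$ of $H-S$ with $N(D)=S$ have at least $\gamma n$ vertices in total. If no set shatters $H$, then
\begin{equation}\label{free}
\textit{for $|Z|\le k$, the small components of $H-Z$ have fewer than $2^k\gamma n$ vertices in total.}
\end{equation}
Two separations $(A,B)$ and $(A',B')$ \emph{differ} on the vertices in $(A\triangle A')\cup(B\triangle B')$.

\begin{lemma}[Pattern Lemma]\label{patterns}
The number of sets that shatter $H$ is bounded, and they can be found in linear time. If there are none, we can find in linear time a bounded number of pairs $(P,Q)$ of vertex sets, called \emph{patterns}, such that:
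\begin{enumerate}
\item every separation of order at most $k$ is a $P$--$Q$ separation for some pattern $(P,Q)$;
\item for every pattern $(P,Q)$, any two $P$--$Q$ separations of order at most $k$ differ on at most $\delta_0n$ vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
Given a set $Z$, choose a spanning tree in every large component of $H-Z$. In each tree, greedily choose at least one and at most $1+1/\eta$ vertices whose deletion leaves only subtrees with at most $\eta n$ vertices. Call these subtrees \emph{twigs}. Let $W(Z)$ be the set of all chosen vertices; its size is bounded.

Generate a family $\cZ$ from $\emptyset$ by adding $Z\cup\{u\}$ whenever $Z\in\cZ$, $|Z|<k$ and $u\in W(Z)$. Then $\cZ$ has bounded size. For every set $S$ of at most $k$ vertices, there is $Z\in\cZ$ with $Z\se S$ and $S\cap W(Z)=\emptyset$.

Suppose that $S$ shatters $H$ and $S\ne Z$. The small components of $H-S$ with neighbourhood $S$ all lie in one component of $H-Z$, which must be large. Those that meet $W(Z)$ have at most $2\eta n$ vertices in total. The others are covered by the at most $k$ twigs that meet $S$. This gives at most $(k+2)\eta n<\gamma n$ vertices, a contradiction. So every shattering set lies in $\cZ$.

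Now assume that no set shatters $H$. For every $Z\in\cZ$ and $W\se W(Z)$, take the pattern
\[ P:=Z\cup N[W],\qquad Q:=Z\cup N[W(Z)\sm W]. \]
Then (i) holds. For (ii), note that every twig has a neighbour in $W(Z)$, so it meets $P$ or $Q$. If it avoids the two separators, this determines its side in both separations. Hence the separations differ only on small components of $H-Z$ and on at most $2k$ twigs or single vertices. Now (ii) follows from~\eqref{free}.
\end{proof}

Let $\cL$ be the list of the leftmost and rightmost $P$--$Q$ separations, over all patterns for which these have order at most $k$.

\begin{setting}\label{setting}
No set shatters $H$. For some $j\in\{1,\dots,k\}$, there is a separation of order at most $j$ both whose sides have at least $\delta_jn$ vertices. We take $j$ minimal and put $\delta:=\delta_{j-1}$, so that $\delta_j=4\delta$.
\end{setting}

By the minimality of $j$, or since $H$ is connected if $j=1$,
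\begin{equation}\label{star}
\textit{every separation of order less than $j$ has a side with fewer than $\delta n$ vertices.}
\end{equation}
By Menger's theorem, any two sets of at least $\delta n$ vertices are therefore joined by $j$ disjoint paths. Moreover, by Lemma~\ref{patterns}~(ii), a separation of order $j$ whose sides have at least $2\delta n$ vertices has minimum order for each of its patterns.

A separation $(A,B)$ of order $j$ with $|A|,|B|\ge4\delta n$ is \emph{stuck} if no separation $(A',B')>(A,B)$ of order $j$ satisfies $|A'\sm A|\le\delta n$.

\begin{lemma}\label{stuck}
Assume that no set shatters $H$. In linear time, we can decide whether Setting~\ref{setting} holds, and if so find $j$ and all stuck separations. Every stuck separation belongs to $\cL$.
\end{lemma}

\begin{proof}
Let $(A,B)$ witness the definition of $j$, with $|A|\le|B|$. The rightmost separation for one of its patterns is also a witness. So $j$ can be read off from $\cL$. Similarly, a stuck separation must equal the rightmost separation for its pattern.

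It remains to test whether a given $(A,B)$ is stuck. Suppose that some $(A',B')$ shows that it is not. If both have the same separator, then some component of $H[B^\circ]$ has at most $\delta n$ vertices, and moving it to $A$ shows the same. Otherwise some $v\in A\cap B$ lies in $A'\sm B'$. Let $(P,Q)$ be a pattern of $(A',B')$. The leftmost $(P\cup A\cup N(v))$--$Q$ separation has order $j$ and lies between $(A,B)$ and $(A',B')$. It is distinct from $(A,B)$, because $v$ has a neighbour in $B^\circ$ by~\eqref{star}. So it suffices to inspect the components of $H[B^\circ]$ and a bounded number of leftmost separations.
\end{proof}

\section{How separations with large sides cross}\label{sec:cross}

We assume Setting~\ref{setting} in this section and the next two. A \emph{cross} is a pair of separations $(A_1,B_1)$ and $(A_2,B_2)$ of order at most $j$ whose four \emph{corners}
\[
M_0:=A_1^\circ\cap A_2^\circ,\quad M_1:=A_1^\circ\cap B_2^\circ,\quad M_2:=B_1^\circ\cap B_2^\circ,\quad M_3:=B_1^\circ\cap A_2^\circ
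\]
have at least $3\delta n$ vertices each. Writing $S_1,S_2$ for the two separators, its \emph{centre} is $Z:=S_1\cap S_2$ and its \emph{links} are
\[
L_0:=S_1\cap A_2^\circ,\quad L_1:=S_2\cap A_1^\circ,\quad L_2:=S_1\cap B_2^\circ,\quad L_3:=S_2\cap B_1^\circ.
\]
Indices are taken in $\Z_4$, so that $N(M_i)\se Z\cup L_i\cup L_{i+1}$.

\begin{lemma}[Crossing Lemma]\label{crossing}
Every cross has the following properties.
\begin{enumerate}
\item All links have the same size $w$, and $|Z|+2w=j$.
\item For every $T\se M_i$ with $|T|\ge\delta n$, there are $j$ disjoint paths from $T$ to $Z\cup L_i\cup L_{i+1}$ which lie in $M_i$ except for their last vertices.
\item There are $w$ disjoint $L_i$--$L_{i+1}$ paths with interior in $M_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i). By~\eqref{star} we have $|Z|+|L_i|+|L_{i+1}|\ge j$ for all $i$, while $|Z|+|L_i|+|L_{i+2}|\le j$. Summing over $i$ shows that all of these are equalities.

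(ii). Take initial segments of $j$ disjoint $T$--$M_{i+2}$ paths.

(iii). Take $j$ disjoint $M_{i-1}$--$M_{i+1}$ paths. Each of them meets each of the $j$-sets
\[ Z\cup L_i\cup L_{i+2},\qquad Z\cup L_{i+1}\cup L_{i+2},\qquad Z\cup L_{i+1}\cup L_{i+3} \]
exactly once. So the $w$ paths that meet $L_i$ also meet $L_{i+1}$, and they avoid $Z$ and the other links. Their segments between $L_i$ and $L_{i+1}$ are as desired.
\end{proof}

\begin{lemma}\label{agree}
Consider a cross and a separation $(A,B)$ of order at most $j$. Assume that two corners have at least $\delta n$ vertices each in $A^\circ$, and that the other two have at least $\delta n$ vertices each in $B^\circ$. Then $Z\se A\cap B$. If $w>0$, then the first two corners are consecutive, the link between them lies in $A^\circ$, and the opposite link lies in $B^\circ$.
\end{lemma}

\begin{proof}
Let $T_i$ be $M_i\cap A^\circ$ for the first two corners, and $M_i\cap B^\circ$ for the other two. Apply Lemma~\ref{crossing}~(ii) to each $T_i$. The paths combine into a $T_{i-1}$--$T_i$ path through each vertex of each $L_i$, and a subdivided star with leaves in all four $T_i$ around each vertex of $Z$. These paths and stars are disjoint.

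The separator $A\cap B$ meets every star. It also meets the $w$ paths through $L_i$ whenever $T_{i-1}$ and $T_i$ lie on different sides, which happens for two or four values of $i$. As $|Z|+2w=j$, it has exactly one vertex in each of these and no further vertices. In a star, this vertex separates two leaves from the other two, so it is the vertex in $Z$. If $w>0$, there are only two such values of $i$. The paths through the other two links then avoid $A\cap B$, so they lie on the same side as their ends.
\end{proof}

Now consider a cross with $w>0$. Then $|Z|<j$. Applying~\eqref{star} to unions of components of $H-Z$, we find a component $H_0$ that misses fewer than $\delta n$ vertices of $H$. We call it the \emph{body}. It includes all links, by Lemma~\ref{crossing}~(ii) with $T=M_i\cap H_0$.

Define $\theta\colon H_0\to\Z_8$ as $2i$ on $L_i$ and as $2i+1$ on $M_i$. Along an edge, $\theta$ changes by at most the number of its ends that lie in links. The \emph{cover} $\tilde H$ of the cross has the vertices $(v,t)\in H_0\times\Z$ with $t\equiv\theta(v)\pmod 8$. Two vertices $(u,s)$ and $(v,t)$ are adjacent if $uv\in E(H)$ and $|s-t|\le2$. We call $t$ the \emph{level} of $(v,t)$, and $v$ its \emph{projection}. Two covers of $H_0$ are \emph{equivalent} if some isomorphism between them commutes with the projections and maps each level $t$ to levels within bounded distance of $\pm t$, for a fixed sign. Renaming the sides or separations of a cross yields an equivalent cover.

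Two crosses are \emph{close} if their corners can be matched so that matched corners share at least $\delta n$ vertices.

\begin{keylemma}\label{close}
Close crosses have the same centre. If their links are nonempty, they have equivalent covers.
\end{keylemma}

\begin{proof}
We use primes for the second cross. Apply Lemma~\ref{agree} to each cross and both separations of the other. This gives $Z=Z'$. Assume $w>0$. Then the matching preserves consecutiveness, so we may assume that $M_i$ is matched to $M_i'$. The lemma also shows that $\theta'$ and $\theta$ differ by at most one on the links of both crosses.

Any other vertex lies in a corner of both crosses, so there $\theta'-\theta\in\{0,\pm2,4\}$. Suppose that $\theta'(v)-\theta(v)=4$. At a neighbour $u$ of $v$ in $H_0$, the difference is within two of $4$. So $u$ lies in no link. Hence $u$ lies in the same corners as $v$, and has difference $4$ too. As $H_0$ is connected and includes the links, this is impossible.

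So $\theta'-\theta$ is represented by a function $g\colon H_0\to\{-2,\dots,2\}$ with $|g|\le1$ on the links. Map $(v,t)$ to $(v,t+g(v))$. Consider an edge of $\tilde H$ with exactly $e$ ends projecting to links of the first cross. The levels of its ends differ by at most $e$, and their values of $g$ differ by at most $4-e$. So the new levels differ by at most $4$. This difference is congruent modulo $8$ to a number in $\{-2,\dots,2\}$, so it equals that number. Thus our bijection maps edges to edges. Since both projections are bijective on neighbourhoods, it is an equivalence.
\end{proof}

\section{Rings}\label{sec:ring}

We now turn a cross with $w>0$ into a wheel that depends only on its centre and its cover.

\subsection{Sections}
For $l\in\Z$, let $\tilde L_l$ be the set of the $w$ vertices of level $2l$. It separates the lower levels from the higher ones. The paths from Lemma~\ref{crossing}~(iii) lift to $w$ disjoint double rays in $\tilde H$, the \emph{tracks}. They cover all $\tilde L_l$, and we direct them so that levels never decrease.

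A \emph{section} is a set $K$ of $w$ vertices such that no component of $\tilde H-K$ has levels unbounded in both directions. Equivalently, $K$ has one vertex on each track, and it separates the parts of the tracks \emph{before} $K$ from the parts \emph{after} $K$. We order the sections trackwise.

The trackwise minimum $K\wedge K'$ of two sections is a section. Indeed, otherwise some path with interior off the tracks joins a vertex before both $K$ and $K'$ to a vertex after one of them. The same holds for the maximum $K\vee K'$.

\begin{lemma}\label{short}
The levels of every section lie in $\{2l-1,2l,2l+1\}$ for some $l$.
\end{lemma}

\begin{proof}
Otherwise some section $K$ has a vertex of level at most $2l$ and one of level at least $2l+2$, for some $l$. Then the section $(K\vee\tilde L_l)\wedge\tilde L_{l+1}$ meets both $\tilde L_l$ and $\tilde L_{l+1}$. Let $K'$ be its projection. Every component of $H[M_l]-K'$ has its neighbourhood in $Z\cup L_l\cup K'$ or in $Z\cup K'\cup L_{l+1}$. Both sets have fewer than $j$ vertices. Two applications of~\eqref{star} give $|M_l|<2\delta n$, a contradiction.
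\end{proof}

Let $\tilde Y$ be the union of all sections. A \emph{step} is a pair $(y,y')$ of vertices of $\tilde Y$ that are consecutive, among those of $\tilde Y$, on a track. It is \emph{done} at a section $K$ if $y$ is before $K$.

\begin{lemma}\label{chain}
There is a chain $\dots<\tilde K_0<\tilde K_1<\dots$ of sections that covers $\tilde Y$, and in which consecutive members differ by at most one step on each track. Up to shifting and reversing the indices, it is invariant under equivalences of covers.
\end{lemma}

\begin{proof}
Let the \emph{height} of a section count the steps done at it, relative to a fixed section. For a step $e=(y,y')$, let $K^-(e)$ be the greatest section at which $e$ is not done, and let $K^+(e)$ be the least section at which it is done. These are the greatest section containing $y$ and the least containing $y'$, so they exist by Lemma~\ref{short}. The \emph{time} of $e$ is the sum of their heights.

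If $e'$ is done at $K^+(e)$, then $e'$ is done wherever $e$ is. So $K^+(e')\le K^+(e)$ and $K^-(e')\le K^-(e)$, and the time of $e'$ is at most that of $e$. Along a track, times increase strictly. Given $s\in\Z$, take on each track the last step $e$ of time at most $s$, and form the maximum of these $w$ sections $K^+(e)$. The steps done at the resulting section are precisely those of time at most $s$. As $s$ varies, these sections form the desired chain.

A vertex of $\tilde Y\sm K$ is before $K$ if and only if the levels in its component of $\tilde H-K$ are unbounded below. This relation determines the order of the sections, their heights up to a constant, and the sections $K^\pm(e)$ for the step starting at a given vertex. So the chain does not depend on the choice of tracks. Finally, the construction is symmetric under reversing the tracks.
\end{proof}

\subsection{From sections to wheels}
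Adding $8$ to all levels is an equivalence, so it maps $\tilde K_i$ to $\tilde K_{i+r}$ for some fixed $r$. By Lemma~\ref{short}, every track passes three links strictly between these two sections, so $r\ge4$. Let $K_i$, for $i\in\Z_r$, and $Y$ be the projections of $\tilde K_i$ and $\tilde Y$. The sets $K_i$ are distinct, again by Lemma~\ref{short}. We call $K_i\cup K_{i+1}$ the $i$th \emph{slab}.

An \emph{item} is a vertex of $Y$ or a component of $H_0-Y$. Since $Y$ includes the links, every such component lies in one corner, so it lifts isomorphically to $\tilde H$. A lifted item \emph{fits} the index $i$ if it is a vertex of $\tilde K_i\cup\tilde K_{i+1}$, or a component with all its neighbours in this set.

\begin{keylemma}\label{wheel}
The indices that a lifted item fits form a finite nonempty interval. The torso of $Z\cup Y$ in $H$ is a $k$-wheel with centre $Z$, whose bags are the slabs. Every component of $H-(Z\cup Y)$ lies in a corner and has at most $j$ neighbours.
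\end{keylemma}

\begin{proof}
The first assertion is clear for vertices of $\tilde Y$. If the intervals of two such vertices are disjoint, then one is before and the other after some $\tilde K_i$. So the intervals intersect whenever the vertices are adjacent, or have neighbours in the same component of $\tilde H-\tilde Y$. Pairwise intersecting intervals have a common point. This proves the first assertion, and shows that the slabs form a cycle-decomposition of the torso minus $Z$. It also gives the bound $|Z|+2w=j$.

The levels of $\tilde K_{i-1}\cup\tilde K_i\cup\tilde K_{i+1}$ lie in an interval $[2l-2,2l+2]$, on which the projection is injective. So the adhesion-sets are the $K_i$. The tracks provide the $w$ disjoint paths in each bag.
\end{proof}

The two ends of the interval of an item, taken modulo $r$, are its \emph{first} and \emph{last slab}. The \emph{ring} of the cross consists of $Z$, the cyclic sequence $(K_i)$, and the first and last slabs of all items, considered up to rotation and reversal. By Lemmas~\ref{close} and~\ref{chain}, close crosses have the same ring. Every isomorphism $H\to H'$ maps the ring of a cross to the ring of its image.

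\subsection{Confirmed rings}
Let every item give half its number of vertices to its first slab, and half to its last. This defines the \emph{weight} of a slab, and of an arc of consecutive slabs. A ring is \emph{confirmed} if its cycle can be split into four arcs of weight at least $8\delta n$ each. A slab is \emph{heavy} if its weight is at least $\delta n$.

\begin{lemma}\label{arcs}
Assign every item of a ring to its first slab. If the cycle is split into four arcs that receive at least $4\delta n$ vertices each, then some cross with the same ring has corners that contain all but at most $\delta n$ of the vertices received by the respective arcs.

In particular, every confirmed ring is the ring of a cross whose corners have at least $5\delta n$ vertices each.
\end{lemma}

\begin{proof}
Let the arcs begin at $a_0<a_1<a_2<a_3$, and put $a_{l+4}:=a_l+r$. Add the vertices outside $H_0\cup Z$ to the first arc. Cutting the cycle at $a_l$ and $a_{l'}$ defines a separation of $H$ with separator $Z\cup K_{a_l}\cup K_{a_{l'}}$. So the four sets $K_{a_l}$ are disjoint, by~\eqref{star}. The two opposite pairs thus give a cross with centre $Z$, links $K_{a_l}$ and corners as claimed.

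In $\tilde H$, give the new level $2l$ to $\tilde K_{a_l}$, and $2l+1$ to the other vertices assigned to the indices $a_l,\dots,a_{l+1}-1$. Adjacent vertices get levels that differ by at most two. So this identifies $\tilde H$ with the cover of the new cross.

The items that fit both $i-1$ and $i$ lie in $K_i$ or are cut off by $Z\cup K_i$. They avoid a corner, by Lemma~\ref{short}. So they have fewer than $\delta n$ vertices in total, by~\eqref{star}. Hence an arc of weight at least $8\delta n$ receives at least $6\delta n$ vertices, which gives the last assertion.
\end{proof}

\begin{lemma}\label{confirm}
If all corners of a cross with $w>0$ have at least $11\delta n$ vertices, then its ring is confirmed.
\end{lemma}

\begin{proof}
Choose indices $a_l$ such that $\tilde K_{a_l}$ meets $\tilde L_l$ and $a_{l+4}=a_l+r$. By Lemma~\ref{short} they are strictly increasing, and $\tilde L_{l+1}$ is after $\tilde K_{a_l}$.

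Let $F$ be the set of vertices of level $2l+1$ outside $\tilde K_{a_l}$ whose items fit an index less than $a_l$. Every neighbour of $F$ also belongs to an item that fits such an index. So $N(F)\se\tilde L_l\cup\tilde K_{a_l}$. As $|Z\cup L_l\cup K_{a_l}|<j$, we obtain $|F\cup\tilde K_{a_l}|<\delta n$ from~\eqref{star}. Symmetrically, fewer than $\delta n$ vertices of level $2l+1$ belong to items that fit an index at least $a_{l+1}$. Since $|M_l\cap H_0|\ge10\delta n$, the slabs $a_l,\dots,a_{l+1}-1$ have total weight at least $8\delta n$.
\end{proof}

\begin{lemma}\label{unique}
At most one ring of $H$ has no heavy slab.
\end{lemma}

\begin{proof}
Consider two such rings. In both, the assignment from Lemma~\ref{arcs} gives each slab fewer than $2\delta n$ vertices. So the second is the ring of a cross whose corners $T_0,\dots,T_3$ have at least $n/5$ vertices each.

Walk around the first ring. End the current arc as soon as it has received $4\delta n$ vertices of some $T_i$ that has not yet been used, and declare one such $T_i$ used. This arc has received fewer than $6\delta n$ vertices of each previously unused $T_i$. So we can form three arcs in this way, and the rest of the cycle receives at least $4\delta n$ vertices of the last $T_i$. By Lemma~\ref{arcs}, the first ring is the ring of a cross that is close to the cross with corners $T_i$. Hence the two rings are equal.
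\end{proof}

For crosses with empty links we use the following analogue. A set $Z$ of $j$ vertices is a \emph{confirmed centre} if the large components of $H-Z$ can be split into four groups with at least $5\delta n$ vertices each.

\begin{keylemma}\label{findrings}
The number of confirmed rings and confirmed centres is bounded, and they can be found in linear time. If there are none, then every cross has a corner with fewer than $11\delta n$ vertices.
\end{keylemma}

\begin{proof}
The last assertion follows from Lemma~\ref{confirm} if $w>0$, and from~\eqref{free} if $w=0$.

Every confirmed ring or centre belongs to a cross whose corners have at least $5\delta n$ vertices. Replace its two separations with the leftmost separations for their patterns. Each corner loses at most $2\delta_0n$ vertices, so we obtain a close cross formed by two members of $\cL$. It has the same centre and, if $w>0$, the same ring. It therefore suffices to go through the pairs from $\cL$.

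A centre is tested by trying all groupings of the boundedly many large components. To compute a ring, it suffices by Lemma~\ref{short} to work in a bounded number of consecutive levels of $\tilde H$. There the sections are the minimum separators between two sets $\tilde L_l$. These correspond to the closed sets in the residual digraph of the flow formed by the tracks, after the usual splitting of vertices~\cite{PQ}. The least closed set containing a given node consists of the nodes reachable from it or from the source. Its last position on each track can be computed for all nodes in linear time, by processing the strong components in topological order. Doing this in both directions yields $\tilde Y$ and all sections $K^\pm(e)$.

The times are integers of absolute value $O(n)$, so bucket sort gives the chain. The intervals and weights of the items follow directly. Finally, we find for every slab the shortest arc of weight at least $8\delta n$ that starts there, in one sweep around the cycle. This decides whether the ring is confirmed.
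\end{proof}

\section{The cross-free case}\label{sec:tube}

\begin{keylemma}\label{tube}
Assume that no separation is stuck, and that every cross has a corner with fewer than $11\delta n$ vertices. Then there is a canonical family of one, two or three separations of order $j$, all whose sides have at least $0.3n$ vertices. Their separators can be found in time $O(m\log n)$.
\end{keylemma}

\begin{proof}
Let $\cM$ be the set of separations $(A,B)$ of order $j$ with $0.3n\le|A|\le0.5n$. Since no separation is stuck, we can enlarge either side of the separation from Setting~\ref{setting} in steps of at most $\delta n$ vertices. So $\cM\neq\emptyset$. For the same reason,
\begin{equation}\label{grow}
\textit{every member of $\cM$ is less than or equal to a member $(A,B)$ with $|A|\ge0.4n$.}
\end{equation}

\emph{Classes.} Put $\sigma:=12\delta$, and let $(A,B),(A',B')\in\cM$ with $|A|\le|A'|$. By assumption, one of the sets $A\cap A'$, $A\cap B'$, $B\cap A'$ and $B\cap B'$ has fewer than $\sigma n$ vertices. Since $|B\cap B'|\ge|A\cap A'|$ and $|A\sm A'|\le|A'\sm A|$, it follows that
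\[ |A\cap A'|<\sigma n\qquad\text{or}\qquad|A\sm A'|<\sigma n. \]
In the latter case we call the two members \emph{parallel}. If two members are parallel to a third, then their left sides share at least $(0.6-2\sigma-0.5)n>\sigma n$ vertices. So being parallel is an equivalence relation. It has at most three classes, as $4\cdot0.3-6\sigma>1$. Our family consists of the joins of these classes.

\emph{Joins.} Fix a class, and join its members one at a time. When a member is added, its meet with the current join has at least $\delta n$ vertices on both sides. So this meet has order at least $j$, by~\eqref{star}. By induction, every join of members of the class has order at most $j$.

We claim that its left side has fewer than $0.6n$ vertices. Start with a member $(A_0,B_0)$ for which $|A_0|$ is maximal. Every member has fewer than $\sigma n$ vertices of its left side outside $A_0$. If the claim fails, we therefore reach a join $(J,J')$ with $0.6n\le|J|<(0.6+\sigma)n$. It has order exactly $j$. Let $S$ be its separator.

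Each vertex of $S$ lies in the separator of one of the members used. Let $(J_0,J_0')$ be the join of $(A_0,B_0)$ and at most $j$ such members covering $S$. Its separator includes $S$, and so equals $S$. The same is true after joining any further member $(A,B)$ that was used. So $A\sm J_0$ is a union of components of $H-S$. Hence $J\sm J_0$ is a union of components of $H-S$ with fewer than $\sigma n$ vertices each, and $|J\sm J_0|\ge(0.1-j\sigma)n>100\delta n$. We can thus split the components of $H-S$ into four groups of at least $11\delta n$ vertices. They are the corners of a cross, a contradiction.

So the join $(U,U')$ of the whole class has at least $0.3n$ vertices on both sides, and order exactly~$j$.

\emph{Algorithm.} Consider each pattern $(P,Q)$ whose leftmost separation lies in $\cM$, and fix $j$ disjoint $P$--$Q$ paths. Call a vertex $y$ on one of them \emph{early} if the leftmost $(P\cup\{y\})$--$Q$ separation lies in $\cM$. Equivalently, $y\in A$ for some minimum $P$--$Q$ separation $(A,B)$ with $|A|\le0.5n$. So the early vertices form an initial segment of the path. Find the last one by binary search, with $O(\log n)$ flow computations, and record its separation. This records a bounded number of members of $\cM$, which we sort into classes.

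Let $u\in U\cap U'$. By~\eqref{grow}, $u$ lies in the separator of a member $(A,B)$ of the class with $|A|\ge0.4n$. Every pattern of $(A,B)$ is among those considered, and $u$ is an early vertex on one of its paths. So $u$ lies in the left side of a recorded member of the class. Hence the separator of the join of the recorded members of the class includes $U\cap U'$. As it has at most $j$ vertices, it equals $U\cap U'$.
\end{proof}

\section{Proof of the Centre Lemma}\label{sec:centre}

\begin{proof}[Proof of Key Lemma~\ref{centre}]
If $|H|<1/\eta$, we take $X:=V(H)$. Otherwise we use the first of the following cases that applies.

\emph{Case 1: some set shatters $H$.} Let $X$ be the union of all shattering sets. Its size is bounded by Lemma~\ref{patterns}. Every component of $H-X$ is small or misses at least $\gamma n$ vertices.

\emph{Case 2: Setting~\ref{setting} fails.} Then $V(H)$ is $(\delta_kn,k)$-unbreakable. Let $X$ be the core for $W=V(H)$, $p=\delta_kn$ and $\ell=k$. By the Core Lemma, $X$ is $(\beta(k),k)$-unbreakable, and every component of $H-X$ has at most $\delta_kn$ vertices and at most $\beta(k)$ neighbours.

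\emph{Case 3: there is a stuck separation, a confirmed centre, or a confirmed ring with a heavy slab.} Let $X$ be the union of
\begin{itemize}
\item the separators of all stuck separations,
\item all confirmed centres, and
\item the sets $Z\cup K_i\cup K_{i+1}$ for all heavy slabs of all confirmed rings.
\end{itemize}
A ring has at most $1/\delta$ heavy slabs. So $X$ has bounded size, by Lemmas~\ref{stuck} and~\ref{findrings}. Each of the listed sets is the separator of a separation with at least $\delta n$ vertices on both sides. For a heavy slab, one side consists of $Z$ and the items that fit it; by Lemma~\ref{short}, these items lie in five consecutive levels and so avoid a corner. Hence every component of $H-X$ misses at least $\delta n\ge\gamma n$ vertices.

\emph{Case 4: there is a confirmed ring.} It has no heavy slab, so it is unique by Lemma~\ref{unique}. Let $X:=Z\cup Y$, and apply Lemma~\ref{wheel}.

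\emph{Case 5: none of the above.} By Lemma~\ref{findrings}, the hypotheses of Lemma~\ref{tube} hold. Let $X$ be the union of the at most three separators it provides. Then $|X|\le3k$, and every component of $H-X$ has at most $0.7n$ vertices.

Choose $c$ to be at least $1/\eta$, at least $\beta(k)$, and at least the bounds on $|X|$ in Cases 1, 3 and~5. A set of at most $c$ vertices is $(c,k)$-unbreakable, so (i) and (ii) hold in every case.

Neither the cases nor the sets $X$ are defined in terms of patterns or of $\cL$, which only serve to count and find them. Hence the construction is canonical. The running time follows from the lemmata cited in the five cases.
\end{proof}

\end{document}
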